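\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A_2}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Sharp two weight inequality]{The Sharp Testing Constant in the Two Weight Inequality for the Hilbert Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For locally finite positive measures $\sigma,\omega$ on $\mathbb R$, write $\cN$ for the norm of the Hilbert transform from $L^2(\sigma)$ to $L^2(\omega)$, $\cH$ and $\cH^*$ for the two interval testing constants, and $\cA$ for the Poisson $A_2$ constant. We prove
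\[
\cN\le \frac{3\sqrt3}{2}\max\{\cH,\cH^*\}+C\cA ,
\]
and we show that $3\sqrt3/2$ cannot be lowered, however large $C$ is taken. More precisely, we find the least continuous function $\Phi$ for which $\cN\le\Phi(\cH,\cH^*)+C\cA$. No energy condition is assumed. The proof rests on Green's formula and on an identity linking the symbols of the two paraproducts. It does not use the known forms of the two weight theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine how the two weight norm of the Hilbert transform depends on the testing constants, up to an error of the size of the $A_2$ constant.

By a \emph{weight} we mean a locally finite positive Borel measure on $\mathbb R$. Fix a Borel function $\chi:[0,\infty)\to[0,1]$ which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$, and set
\[
H\nu(x)\equiv\int\frac{d\nu(s)}{x-s},\qquad
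H_\varepsilon\nu(x)\equiv\int\chi\Big(\frac{|x-s|}{\varepsilon}\Big)\frac{d\nu(s)}{x-s}.
\]
Given weights $\sigma,\omega$, let $\cN,\cH,\cH^*$ be the best constants in
\begin{gather}
\|H_\varepsilon(f\sigma)\|_{L^2(\omega)}\le\cN\|f\|_{L^2(\sigma)},\label{e.N}\\
\int_I|H_\varepsilon(\one_I\sigma)|^2d\omega\le\cH^2\sigma(I),\qquad
\int_I|H_\varepsilon(\one_I\omega)|^2d\sigma\le(\cH^*)^2\omega(I),\label{e.test}
\end{gather}
for all $\varepsilon>0$, compactly supported $f$ and bounded intervals $I$. The $A_2$ constant is given by
\[
\cA^2\equiv\sup_I\mathsf P(I,\sigma)\mathsf P(I,\omega),\qquad
\mathsf P(I,\nu)\equiv\int\frac{|I|\,d\nu(x)}{(|I|+\operatorname{dist}(x,I))^2}.
\]
Throughout, a star marks the \emph{dual} object, in which the two weights change places. The letter $C$ and the symbols $\lesssim$, $\approx$ refer to absolute constants.

Nazarov, Treil and Volberg conjectured that, for weights without common point masses, $\cN$ is finite exactly when $\cA,\cH,\cH^*$ are. They proved this under their Pivotal Conditions \cite{NTV2,Vol}. Lacey, Sawyer and Uriarte-Tuero \cite{LSU} weakened the side condition to an Energy Hypothesis, with constants $\mathcal F_{\gamma,\varepsilon},\mathcal F^*_{\gamma,\varepsilon}$. Their main theorem bounds $\cN$ by a multiple of
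\[
\max\{\cA,\cH,\cH^*,\mathcal F_{\gamma,\varepsilon},\mathcal F^*_{\gamma,\varepsilon}\}.
\]
The side condition was removed by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{Lac}, so that
\begin{equation}\label{e.known}
\cN\lesssim\cH+\cH^*+\cA .
\end{equation}
Hyt\"onen \cite{Hyt} allowed common point masses, using an $A_2$ condition with holes. It is now known that $\cN\approx\cH+\cH^*$. Li, Shen, Volberg and Wick \cite{LSVW} prove this for the Riesz transforms in every dimension, and attribute the case of the line to Sawyer and Wick. The $L^p$ theorem is due to Li, Sawyer, Shen and Wick \cite{LSSW}.

These results identify $\cN$ only up to an unspecified factor. For positive model operators one knows more. The norm of the dyadic Carleson embedding, for instance, is at most twice its testing constant, and $2$ is optimal. We prove a statement of this kind for the Hilbert transform.

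\subsection{The optimal estimate}

\begin{definition}
Set $\Phi(0,0)\equiv0$, and for other $h,h_*\ge0$ define $\Phi(h,h_*)>0$ by
\begin{equation}\label{e.Phi}
\Phi(h,h_*)^{-2}\equiv\max\big\{\tau(1-\tau h^2)(1-\tau h_*^2)\;:\;0\le\tau\le\max\{h,h_*\}^{-2}\big\}.
\end{equation}
\end{definition}

The function $\Phi$ is continuous, homogeneous of degree one, and strictly increasing in each variable. Moreover
\[
\Phi(h,0)=2h,\qquad \Phi(h,h)=\tfrac{3\sqrt3}{2}h .
\]
At the maximum in \eqref{e.Phi} we have $(1-\tau h^2)^{-1}+(1-\tau h_*^2)^{-1}=3$, so both $1-\tau h^2$ and $1-\tau h_*^2$ are at least $\frac12$. It follows that
\begin{equation}\label{e.lip}
\Phi(h+c,h_*+c)\le\Phi(h,h_*)+Cc,\qquad c\ge0 .
\end{equation}
Indeed, use the same $\tau$ if $c\le\frac1{10}\max\{h,h_*\}$, and otherwise note that the left side is $O(c)$.

\begin{theorem}\label{t.main}
For all weights $\sigma,\omega$,
\begin{equation}\label{e.main}
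\cN\le\Phi(\cH,\cH^*)+C\cA .
\end{equation}
In particular, $\cN\le\frac{3\sqrt3}{2}\max\{\cH,\cH^*\}+C\cA$.
\end{theorem}

The function $\Phi$ is optimal at every point.

\begin{theorem}\label{t.sharp}
For all $h,h_*>0$ there is a sequence of pairs of weights, with finite disjoint supports, along which
\[
\cA\to0,\qquad\cH\to h,\qquad\cH^*\to h_*,\qquad\cN\to\Phi(h,h_*).
\]
\end{theorem}

Thus every estimate $\cN\le\Psi(\cH,\cH^*,\cA)$ with $\Psi$ continuous has $\Psi(h,h_*,0)\ge\Phi(h,h_*)$.

\begin{remark}
The last term in \eqref{e.main} cannot be omitted. We show in \S\ref{s.three} that the best constant in $\cN\le C\max\{\cH,\cH^*\}$ is at least $3$; we do not determine that constant. Also, $\cA<\infty$ excludes common point masses, as in \cite{LSU,LSSU,Lac}. We do not prove \eqref{e.main} with Hyt\"onen's constant in place of $\cA$.
\end{remark}

The proof uses neither dyadic grids nor stopping intervals. Green's formula splits the Hilbert transform into two paraproducts and a term controlled by $\cA$. Carleson embedding then gives $\cN\le2\cH+2\cH^*+C\cA$, which is already a short proof of \eqref{e.known}. To reach $\Phi$, we divide the half-plane into two regions, on each of which only one paraproduct matters. This is possible because of the identity \eqref{e.rigid}, which comes from the product formula for Cauchy integrals.

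Green's formula was applied to weighted estimates for the Hilbert transform by Nazarov and Treil \cite{NT}, by Treil, Volberg and Zheng \cite{TVZ}, and by Petermichl and Wittwer \cite{PW}. It gave explicit constants in the reproducing kernel theorems of \cite{PTW,Tre}. In \S\ref{s.green} we use the Bellman function of Nazarov, Treil and Volberg for Carleson embedding, see \cite{NTV1}. The weights of \S\ref{s.example} are of Cantor type, in the spirit of the example in \cite{LSU}.

\section{Consequences of the $A_2$ and Testing Conditions}

Let $z$ range over the upper half-plane, let $y=\operatorname{Im}z$, and put
\[
P\nu(z)\equiv\int\frac{y\,d\nu(x)}{|x-z|^2},\quad u\equiv P\sigma,\quad v\equiv P\omega,\quad r\equiv\sqrt{uv},\quad A\equiv\sup r .
\]
Then $A\approx\cA$. Computing the area of the triangle with vertices $z,x,s$ gives
\begin{equation}\label{e.area}
|x-z|\,|s-z|\ge y\,|x-s|,\qquad x,s\in\mathbb R .
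\end{equation}

\subsection{Reduction to Finite Pairs}

A \emph{finite pair} consists of two nonzero weights with finite disjoint supports. For such a pair no truncation is needed. We write $Tf\equiv H(f\sigma)$, and $\cH_0,\cH_0^*$ for the constants in \eqref{e.test} with $H$ in place of $H_\varepsilon$.

\begin{lemma}\label{l.reduce}
Theorem~\ref{t.main} holds if every finite pair satisfies
\begin{equation}\label{e.finite}
\|T\|\le\Phi(\cH_0,\cH_0^*)+CA .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\varepsilon$ and $n$. For $|j|\le n$ let $Q_j=[j\varepsilon,(j+1)\varepsilon)$, $s_j=j\varepsilon$ and $x_j=(j+\frac12)\varepsilon$. Define
\[
\sigma'=\sum_j\sigma(Q_j)\delta_{s_j},\qquad\omega'=\sum_j\omega(Q_j)\delta_{x_j},
\]
which we may assume to be nonzero. On $Q_k\times Q_j$ the kernel of $H_\varepsilon$ differs from $(x_k-s_j)^{-1}$ by at most
\[
\frac{C\varepsilon}{(\varepsilon+|x-s|)^2}\lesssim\sum_{i\ge0}2^{-i}\,\frac{\one_{\{|x-s|<2^i\varepsilon\}}}{2^i\varepsilon}.
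\]
Each fraction on the right is the kernel of an operator of norm $\lesssim\cA$, as one sees by cutting the line into intervals of length $2^i\varepsilon$. So the difference of the two kernels has norm $\lesssim\cA$. In particular, the compression of $H_\varepsilon(\cdot\,\sigma)$ to $\bigcup Q_j$ has norm at most $\|T'\|+C\cA$, where primes refer to $(\sigma',\omega')$.

Next, $A'\lesssim\cA$. For $y\ge\varepsilon$ we have $u'\lesssim u$ and $v'\lesssim v$. For $y<\varepsilon$ let $z'=\Re z+i\varepsilon$. One of $s_j,x_k$ is at distance at least $\varepsilon/4$ from $\Re z$, and $y/|a-z|$ is nondecreasing in $y$ for real $a$. Therefore
\[
\frac{y}{|s_j-z||x_k-z|}\lesssim\frac{\varepsilon}{|s_j-z'||x_k-z'|},
\]
and $(u'v')(z)\lesssim(u'v')(z')$.

Finally, given an interval $I$, apply \eqref{e.test} to the union of the $Q_j$ with $s_j\in I$. This union contains all the points $x_k\in I$ with at most one exception. The exception contributes at most $A'^2\sigma'(I)$ to the testing integral, by Cauchy--Schwarz and
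\[
\omega'(\{x_k\})\int\frac{d\sigma'(s)}{(x_k-s)^2}=\lim_{y\to0}(u'v')(x_k+iy).
\]
So $\cH_0'\le\cH+C\cA$, and the dual bound is proved in the same way. Now use \eqref{e.finite} and \eqref{e.lip}, and let $n\to\infty$.
\end{proof}

From here on $(\sigma,\omega)$ is a finite pair, and $f\in L^2(\sigma)$, $g\in L^2(\omega)$ are real. We write $|\sigma|,|\omega|$ for the total masses.

\subsection{The Weak Boundedness Condition}

We regard gradients as complex numbers: $\nabla=\partial_1+i\partial_2$ and $a\cdot b=\Re(\bar ab)$. Thus $\nabla$ annihilates analytic functions. Set
\[
D\equiv\tfrac12\Delta,\qquad p\equiv\nabla\log u,\qquad q\equiv\nabla\log v,\qquad\ell\equiv p-q,
\]
\[
L_\sigma F\equiv\frac{D(uF)}u=DF+p\cdot\nabla F,\qquad L_\omega F\equiv\frac{D(vF)}v=DF+q\cdot\nabla F .
\]
The operator $L_\sigma$ annihilates every function $P(f\sigma)/u$, and $L_\omega$ every $P(g\omega)/v$. The symbols of our paraproducts will be
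\[
b\equiv\frac{P((H\sigma)\omega)}{v},\quad b^*\equiv-\frac{P((H\omega)\sigma)}{u},\qquad
\beta\equiv\sqrt{\frac vu}\,\nabla b,\quad\beta^*\equiv\sqrt{\frac uv}\,\nabla b^* .
\]

Let $S(z)=\int(z-s)^{-1}d\sigma(s)$ and $S^*(z)=\int(x-z)^{-1}d\omega(x)$. Their imaginary parts are $-u$ and $v$, so $\nabla\Re S=iup$ and $\nabla\Re S^*=-ivq$. Partial fractions give
\[
SS^*=\int\frac{H\sigma(x)}{x-z}\,d\omega(x)-\int\frac{H\omega(s)}{z-s}\,d\sigma(s).
\]
Taking imaginary parts, we may define
\[
W\equiv v(b-\Re S)=u(b^*-\Re S^*),\qquad m\equiv\frac Wr+ir .
\]
Then
\begin{gather}
m=\sqrt{v/u}\,(b-S),\qquad\bar m=\sqrt{u/v}\,(b^*-S^*),\label{e.m}\\
r\beta=\nabla W-Wq+ir^2p,\qquad r\beta^*=\nabla W-Wp-ir^2q .\label{e.beta}
\end{gather}
More generally, with $S_f(z)=\int f(s)(z-s)^{-1}d\sigma(s)$, set
\begin{align}
W_{f,g}&\equiv P(g\,Tf\,\omega)-P(g\omega)\Re S_f\notag\\
&=\Re\iint\frac{y}{(x-\bar z)(s-z)}\,\frac{f(s)g(x)}{x-s}\,d\sigma(s)\,d\omega(x).\label{e.Wfg}
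\end{align}
Thus $W=W_{1,1}$, and
\begin{equation}\label{e.DW}
DW_{f,g}=-\big(i\nabla P(f\sigma)\big)\cdot\nabla P(g\omega).
\end{equation}
The number $m(z)$ is the bilinear form of $T$ on the normalized Cauchy kernels at $z$. It is controlled by the $A_2$ condition alone.

\begin{lemma}\label{l.wbp}
We have $|m|\le4A$ and $|\langle T1,1\rangle_\omega|\le4A\sqrt{|\sigma||\omega|}$.
\end{lemma}

\begin{proof}
By \eqref{e.DW}, $|DW|=r^2|(ip)\cdot q|\le\frac12r^2|p+q||\ell|$. Since $\nabla r=\frac12r(p+q)$ and $Dr=-\frac18r|\ell|^2$,
\[
-D(4Ar-r^2)=\tfrac18(4A-2r)r|\ell|^2+\tfrac14r^2|p+q|^2\ge|DW| .
\]
So the functions $4Ar-r^2\pm W$ are superharmonic. By \eqref{e.Wfg} and \eqref{e.area} they are bounded, and they tend to zero at every real point outside the two supports. Hence they are nonnegative, and $|m|\le|W|/r+r\le4A$. For the second claim, multiply $|W(iy)|\le4Ar(iy)$ by $y$ and let $y\to\infty$.
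\end{proof}

\subsection{The Variance Condition}

The testing conditions enter only through the function
\[
V(z)\equiv\frac{P((H\sigma)^2\omega)(z)-v(z)b(z)^2}{u(z)}=\min_{c\in\mathbb C}\frac{P(|H\sigma-c|^2\omega)(z)}{u(z)}
\]
and its dual $V^*$. Since $D(vb^2)=v|\nabla b|^2$, we have
\begin{equation}\label{e.LV}
L_\sigma V=-|\beta|^2 .
\end{equation}

\begin{lemma}\label{l.var}
We have $\sqrt V\le\cH_0+CA$ and $\sqrt{V^*}\le\cH_0^*+CA$.
\end{lemma}

\begin{proof}
We use Muckenhoupt's form of Hardy's inequality \cite{Muc}: for measures $\mu,\nu$ on $[0,\infty)$,
\begin{equation}\label{e.hardy}
\int\Big(\int_{[0,\tau]}F\,d\mu\Big)^2d\nu(\tau)\le4\sup_{R\ge0}\mu([0,R])\,\nu([R,\infty))\int F^2d\mu .
\end{equation}
Evaluating $uv$ at $a+iR$ gives
\begin{equation}\label{e.tail}
\sigma([a-R,a+R])\int\frac{d\omega(x)}{\max\{R,|x-a|\}^2}\le4A^2 .
\end{equation}
By \eqref{e.hardy}, \eqref{e.tail} and their duals, for each real $a$ the kernel
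\begin{equation}\label{e.max}
\max\{|x-a|,|s-a|\}^{-1}
\end{equation}
defines an operator from $L^2(\sigma)$ to $L^2(\omega)$ of norm $\lesssim A$.

After a translation and a rescaling, it suffices to bound $V(i)$. Let $k(x)=|x-i|^{-1}$ and $I_\tau=[-\tau,\tau]$, and let $\nu$ be the measure on $[0,\infty)$ with $\nu([\tau,\infty))=k(\tau)^2$. Then
\[
u(i)=\|k\|_{L^2(\sigma)}^2=\int\sigma(I_\tau)\,d\nu(\tau).
\]
For $s\notin I_\tau$ we use $|\frac1{x-s}-\frac1{i-s}|=\frac{k(s)}{k(x)|x-s|}$. This gives, for $x\in I_\tau$,
\begin{align*}
|H\sigma(x)-S(i)|\le{}&|H(\one_{I_\tau}\sigma)(x)|+\int_{I_\tau}k\,d\sigma\\
&+\int_{I_{2\tau}\setminus I_\tau}\frac{d\sigma(s)}{|x-s|}+\frac2{k(x)}\int_{|s|>|x|}\frac{k(s)}{|s|}\,d\sigma(s).
\end{align*}
Take $L^2$ norms with respect to $\one_{\{|x|\le\tau\}}d\omega(x)\,d\nu(\tau)$. The left side has norm at least $\sqrt{u(i)V(i)}$. The first term on the right has norm at most $\cH_0\sqrt{u(i)}$.

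Each of the other three has norm $\lesssim A\sqrt{u(i)}$. For the second term, apply \eqref{e.hardy} with the measure $\omega(I_\tau)d\nu(\tau)$. Its mass on $[R,\infty)$ is at most the integral in \eqref{e.tail} with $a=0$. For the third, use \eqref{e.max} with $a=\pm\tau$, and then $\int\sigma(I_{2\tau})d\nu\le4u(i)$. For the fourth, use \eqref{e.max} with $a=0$.
\end{proof}

By Lemmas~\ref{l.reduce} and~\ref{l.var} and by \eqref{e.lip}, Theorem~\ref{t.main} follows from the next Proposition. Its proof occupies \S\S\ref{s.green}--\ref{s.remain}.

\begin{proposition}\label{p.main}
If $h,h_*>0$, $V\le h^2$ and $V^*\le h_*^2$, then $\|T\|\le\Phi(h,h_*)+CA$.
\end{proposition}

\section{Green's Formula, Carleson Embedding}\label{s.green}

Let $\lambda$ be $\frac2\pi y$ times area measure on the upper half-plane.

\begin{lemma}\label{l.green}
Let $G$ be continuous, with $|G|\le P\mu$ for a finite measure $\mu$. Suppose that $DG\ge F$ in the sense of distributions, where $F$ is locally integrable and its negative part is in $L^1(\lambda)$. Put $M(y)=\frac1\pi\int G(\tau+iy)\,d\tau$. Then
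\[
\int F\,d\lambda\le\liminf_{y\to0}M(y)-\limsup_{y\to\infty}M(y).
\]
In particular, $\int F\,d\lambda\le|\mu|$ if $G\ge0$.
\end{lemma}

\begin{proof}
The function $M$ is continuous and bounded by $|\mu|$. Integrating against expanding smooth cutoffs in $\Re z$ gives $M''(y)\ge\frac2\pi\int F(\tau+iy)\,d\tau$ in the sense of distributions. Test this against the continuous function which vanishes off $[a,c]$, equals $y-a$ on $[a,a']$, and is linear on $[a',c]$. As $c\to\infty$, the left side tends to $M(a)-M(a')$. As $c\to\infty$, $a\to0$ and $a'\to\infty$, the test functions increase to $y$.
\end{proof}

We attach to $f$ and $g$ the functions
\begin{align*}
\phi&\equiv P(f\sigma)/u,&\xi&\equiv\sqrt u\,\phi,&X&\equiv\sqrt u\,\nabla\phi,\\
\psi&\equiv P(g\omega)/v,&\eta&\equiv\sqrt v\,\psi,&Y&\equiv\sqrt v\,\nabla\psi .
\end{align*}
Since $\xi^2\le P(f^2\sigma)$ and $D(\xi^2)=|X|^2$, and likewise for $\eta$, the Lemma gives
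\begin{equation}\label{e.bessel}
\int|X|^2d\lambda\le\|f\|^2_{L^2(\sigma)},\qquad\int|Y|^2d\lambda\le\|g\|^2_{L^2(\omega)} .
\end{equation}
For a constant $\alpha>0$, set
\begin{equation}\label{e.theta}
\theta\equiv\alpha+V,\qquad\zeta\equiv\xi/\theta,\qquad Z\equiv\sqrt u\,\nabla(\phi/\theta),
\end{equation}
so that $X=\theta Z+\zeta\nabla\theta$. By \eqref{e.LV} and the chain rule,
\begin{equation}\label{e.bellman}
D(\xi^2/\theta)=uL_\sigma(\phi^2/\theta)=\zeta^2|\beta|^2+\theta|Z|^2 .
\end{equation}
This yields the Carleson embedding inequality
\begin{equation}\label{e.embed}
\int\big(\zeta^2|\beta|^2+\theta|Z|^2\big)\,d\lambda\le\alpha^{-1}\|f\|_{L^2(\sigma)}^2 .
\end{equation}

\section{Main Decomposition}

Assume from now on that $\|f\|_{L^2(\sigma)}=\|g\|_{L^2(\omega)}=1$. The two paraproducts are the two terms of
\[
\Pi\equiv|\xi\beta|\,|Y|+|\eta\beta^*|\,|X| .
\]

\begin{proposition}\label{p.dec}
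We have $\langle Tf,g\rangle_\omega\le\int\Pi\,d\lambda+8A$.
\end{proposition}

\begin{proof}
Let $U=W_{f,g}-\phi\psi W$. We use \eqref{e.DW}, together with $D\phi=-p\cdot\nabla\phi$ and $D\psi=-q\cdot\nabla\psi$, to compute
\begin{align*}
-DU={}&r^2\big(i(\nabla\phi+\phi p)\big)\cdot(\nabla\psi+\psi q)-\phi\psi r^2(ip)\cdot q+\nabla(\phi\psi)\cdot\nabla W\\
&+W(\nabla\phi\cdot\nabla\psi-\psi\,p\cdot\nabla\phi-\phi\,q\cdot\nabla\psi).
\end{align*}
The terms in $\phi\psi$ cancel. By \eqref{e.beta}, what remains is
\[
-DU=(mX)\cdot Y+\xi\,\beta\cdot Y+\eta\,\beta^*\cdot X\le4A|X||Y|+\Pi .
\]
We may assume that $\Pi\in L^1(\lambda)$, and we apply Lemma~\ref{l.green} to $U$. By \eqref{e.Wfg}, $|U|$ is bounded by a finite sum of multiples of $y/(|x-z||s-z|)$ with $x\ne s$. Hence $M(y)\to0$ as $y\to0$. As $|z|\to\infty$ we have $U=y|z|^{-2}(c+o(1))$, where
\[
c=\langle Tf,g\rangle_\omega-\frac{\int f\,d\sigma}{|\sigma|}\,\frac{\int g\,d\omega}{|\omega|}\,\langle T1,1\rangle_\omega .
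\]
So $M(y)\to c$ as $y\to\infty$, and \eqref{e.bessel} gives $c\le4A+\int\Pi\,d\lambda$. Lemma~\ref{l.wbp} finishes the proof.
\end{proof}

With $\alpha=h^2$, inequality \eqref{e.embed} gives $\int\xi^2|\beta|^2d\lambda\le4h^2$. Therefore
\begin{equation}\label{e.crude}
\|T\|\le2h+2h_*+8A .
\end{equation}

\section{The Paraproducts}

We now estimate the two paraproducts together. Multiplying $\omega$ by a constant, we may assume that the maximum in \eqref{e.Phi} occurs at $\tau=1$. Put
\[
\alpha\equiv1-h^2,\qquad\alpha_*\equiv1-h_*^2 .
\]
These numbers lie in $[\frac12,1]$, and $\Phi\equiv\Phi(h,h_*)=(\alpha\alpha_*)^{-1/2}\ge1$. We use this $\alpha$ in \eqref{e.theta}, so that $\frac12\le\alpha\le\theta\le1$. Likewise $\theta^*\equiv\alpha_*+V^*$. By \eqref{e.crude}, we may assume that $A$ is below any given absolute constant; in particular $A\le\frac12$.

For a parameter $0<\gamma\le1$, set
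\[
\kappa\equiv A+\gamma(1-\theta)\in[A,1],\qquad\cJ\equiv|Y|^2+|Z|^2+\zeta^2|\beta|^2 .
\]
Where $\xi\ne0$, set also
\[
t\equiv\eta/\zeta,\qquad\cR\equiv\Big(t^2+\frac\kappa A\Big)\cJ+\kappa^{-2/3}\big(|Z|^2+\zeta^2|\nabla\theta|^2\big).
\]
The following Lemma disposes of the dual paraproduct wherever $t$ is not too large. It is proved in \S\ref{s.remain}.

\begin{lemma}[Corrector Lemma]\label{l.corr}
There is an absolute constant $C_0\ge1$ with the following property. For each $0<\gamma\le1$ there is a continuous function $\Gamma$, smooth where $\xi\neq0$, such that $|\Gamma|\le C_0A|\xi\eta|$ and
\[
2|\eta\beta^*|\,|X|\le D\Gamma+C_0A\cR\qquad\text{where }\xi\ne0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p.main}]
Fix $\gamma=(16C_0)^{-1}$, and assume $A\le(8C_0)^{-3}$. The error terms will be multiples of
\[
\mathcal I\equiv\cJ+\kappa^{-2/3}\zeta^2|\nabla\theta|^2 .
\]
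We have $\int\mathcal I\,d\lambda\lesssim1$. For $\cJ$ this follows from \eqref{e.bessel} and \eqref{e.embed}. For the other term, note that $L_\sigma\kappa\ge0$, whence
\[
D(\xi^2\kappa^{4/3})\ge\tfrac29\xi^2\kappa^{-2/3}|\nabla\kappa|^2-\tfrac83\kappa^{1/3}|\xi||X||\nabla\kappa|
\ge\tfrac{\gamma^2}9\xi^2\kappa^{-2/3}|\nabla\theta|^2-16|X|^2,
\]
and apply Lemma~\ref{l.green}.

Let $\Gamma^*$ be the dual corrector, and define
\begin{align*}
\cB&\equiv\alpha\xi^2/\theta+\alpha_*\eta^2+\Gamma+A\xi^2/\gamma,\\
\cB^*&\equiv\alpha\xi^2+\alpha_*\eta^2/\theta^*+\Gamma^*+A\eta^2/\gamma .
\end{align*}
Both functions lie between $\frac14(\xi^2+\eta^2)$ and $(1+CA)(\xi^2+\eta^2)$.

Consider a point where $\cB\ge\cB^*$ and $\cB>0$. Multiplying $\cB\ge\cB^*$ by $\gamma$ gives
\[
A\eta^2\le\kappa\xi^2+\tfrac1{16}A(\xi^2+\eta^2).
\]
Hence $\xi\ne0$ and $At^2\le2\kappa$. By the choice of $\gamma$ and the bound on $A$,
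\begin{align}
C_0A\cR&\le3C_0\kappa\cJ+C_0A^{1/3}|Z|^2+C_0A\kappa^{-2/3}\zeta^2|\nabla\theta|^2\notag\\
&\le\tfrac14(1-\theta)\cJ+\tfrac18|Z|^2+3C_0A\mathcal I .\label{e.cost}
\end{align}
On the other hand, $2\Phi^{-1}|\xi\beta||Y|\le\theta(\alpha\zeta^2|\beta|^2+\alpha_*|Y|^2)$. So \eqref{e.bellman} gives
\begin{align}
D(\alpha\xi^2/\theta+\alpha_*\eta^2)&=\alpha\zeta^2|\beta|^2+\alpha_*|Y|^2+\alpha\theta|Z|^2\notag\\
&\ge2\Phi^{-1}|\xi\beta||Y|+\tfrac14(1-\theta)\cJ+\tfrac18|Z|^2 .\label{e.gain}
\end{align}
Combining \eqref{e.cost}, \eqref{e.gain}, $D(\xi^2)\ge0$ and the Corrector Lemma, we obtain
\[
D\cB\ge2\Phi^{-1}\Pi-3C_0A\mathcal I
\]
at this point. The dual inequality holds where $\cB^*\ge\cB$ and $\cB^*>0$.

For $\delta>0$ let $G=\max\{\cB,\cB^*,\delta u\}$. Each of the three functions is smooth near any point at which it equals $G$. The distributional Laplacian of a maximum of smooth functions $G_i$ is at least the smallest Laplacian among those $G_i$ that attain the maximum. (This is Kato's inequality; approximate the maximum by $\frac1n\log\sum e^{nG_i}$.) Thus
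\[
DG\ge2\Phi^{-1}\Pi\,\one_{\{G>\delta u\}}-3C_0A(\mathcal I+\mathcal I^*).
\]
Also $0\le G\le(1+CA)P(f^2\sigma+g^2\omega)+\delta u$. Apply Lemma~\ref{l.green} and let $\delta\to0$. Since $\Pi=0$ where $\xi=\eta=0$, we get
\[
2\Phi^{-1}\int\Pi\,d\lambda\le2+CA .
\]
As $\Phi\le2$, Proposition~\ref{p.dec} now gives $\|T\|\le\Phi+CA$.
\end{proof}

\section{The Remaining Estimate}\label{s.remain}

\subsection{An Identity for the Two Symbols}

\begin{lemma}
We have $\nabla|m|^2=\bar m\beta+m\beta^*$ and
\begin{equation}\label{e.rigid}
L_\omega|m|^2=|\beta|^2-\beta\cdot\beta^*+|\beta^*|^2-(m\ell)\cdot\beta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.m}, $|m|^2=(b-S)(b^*-S^*)$, and the first formula follows. Subtracting the two equations in \eqref{e.beta} gives
\begin{equation}\label{e.diff}
\beta-\beta^*=mp-\bar mq=m\ell+2irq .
\end{equation}
Put $n=b^*-\Re S^*=W/u$. Then $v|m|^2=u(n^2+v^2)$, and
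\[
\nabla n=\nabla b^*+ivq,\qquad L_\sigma n=p\cdot(ivq),\qquad L_\sigma v=v\,p\cdot q .
\]
Therefore
\begin{align*}
L_\omega|m|^2=\frac uvL_\sigma(n^2+v^2)&=|\beta^*+irq|^2+r^2|q|^2+2(irq)\cdot(mp)\\
&=|\beta^*|^2+2(irq)\cdot(\beta^*+mp)+2r^2|q|^2 .
\end{align*}
Here $\beta^*+mp=\beta+\bar mq$ and $(irq)\cdot(\bar mq)=-r^2|q|^2$. So $L_\omega|m|^2=|\beta^*|^2+2(irq)\cdot\beta$. Substitute for $2irq$ from \eqref{e.diff}.
\end{proof}

\subsection{Proof of the Corrector Lemma}

We work where $\xi\ne0$. No constant in this subsection depends on $\gamma$. Quotients at $t=0$ are defined by continuity.

\subsubsection{Differentiation formulas}
Expanding $L_\sigma(\theta\cdot\phi/\theta)=0$ gives
\[
D(\zeta^2)=|Z|^2+\frac2\theta\big(\zeta^2|\beta|^2-\zeta Z\cdot\nabla\theta\big).
\]
Since $A\le\kappa\le1$, it follows that
\begin{equation}\label{e.R}
(1+t^2)\cJ+\frac\kappa A\cJ+\zeta^2|\nabla\theta|^2+|t|\,|D(\zeta^2)|\lesssim\cR .
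\end{equation}
We have $\nabla\zeta=Z+\frac12\zeta p$ and $\nabla\eta=Y+\frac12\eta q$, so $\zeta\nabla t=Y-tZ-\frac12\eta\ell$. Let $F=F(t)$ be smooth and even, and put $\widehat F\equiv F-\frac12tF'$. The function $\zeta^2F$ is homogeneous of degree one in $(\zeta^2,\eta^2)$, and the chain rule gives
\begin{align}
D(\zeta^2F)&=\frac{F'}{2t}|Y|^2+\widehat F\,D(\zeta^2)-\frac{\widehat F'}{t}\big|Y-tZ-\tfrac12\eta\ell\big|^2,\label{e.DF}\\
\nabla(\zeta^2F)&=\zeta^2\big(Fp-\tfrac12tF'\ell\big)+\zeta(2\widehat FZ+F'Y)\label{e.gradp}\\
&=\zeta^2\big(Fq+\widehat F\ell\big)+\zeta(2\widehat FZ+F'Y).\label{e.gradq}
\end{align}
We will also use the product rule
\begin{equation}\label{e.prod}
D(e\Psi)=e\,D\Psi+\Psi L_\sigma e+(\nabla\Psi-\Psi p)\cdot\nabla e,
\end{equation}
which holds equally with $L_\omega,q$ in place of $L_\sigma,p$.

\subsubsection{The four pieces of the corrector}
For $R\in\{A,1\}$ let
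\[
\langle t\rangle_R\equiv\sqrt{t^2+R^2},\qquad F_R\equiv\frac{t^2}{\langle t\rangle_R},\qquad E_R\equiv\frac{t^4}{\langle t\rangle_R^3}=2\widehat F_R .
\]
Direct calculation shows that
\begin{equation}\label{e.EF}
E_R\le F_R\le\min\{|t|,t^2/R\},\quad0\le tF_R'\le2F_R,\quad E_R\le tE_R'\le4E_R,
\end{equation}
and that $|t^2E_R''|\lesssim E_R$. Put $w\equiv E_1+\kappa F_A$ and $w_0\equiv E_1+\kappa E_A\le w$. Then
\begin{equation}\label{e.w}
\frac{t^2}{w}+\frac{F_A^2}{w_0}\lesssim\kappa^{-2/3}+F_1 .
\end{equation}
Indeed, if $|t|\le\kappa^{1/3}$, both fractions are at most $\langle t\rangle_A/\kappa\le2\kappa^{-2/3}$. Otherwise both are at most $t^2/E_1\lesssim t^{-2}+F_1$.

Let $\Psi\equiv\zeta^2w$, and define
\begin{align*}
\Gamma_0&\equiv-\zeta^2F_1,&G_0&\equiv\zeta^2E_1|\ell|^2,\\
\Gamma_1&\equiv(1-\theta)^2\zeta^2F_1,&G_1&\equiv\zeta^2F_1|\nabla\theta|^2,\\
\Gamma_2&\equiv-\kappa\zeta^2F_A,&G_2&\equiv\kappa\zeta^2E_A|\ell|^2,\\
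\Gamma_3&\equiv A^{-2}|m|^2\Psi,&G_3&\equiv A^{-2}\Psi\big(|\beta|^2+|\beta^*|^2\big).
\end{align*}
By \eqref{e.EF} and Lemma~\ref{l.wbp}, $|\Gamma_j|\lesssim\zeta^2|t|\le2|\xi\eta|$. We claim the triangular system of inequalities
\begin{equation}\label{e.tri}
D\Gamma_j\ge\tfrac1{32}G_j-C\Big(\cR+\sum_{i<j}G_i\Big),\qquad j=0,1,2,3 .
\end{equation}

\subsubsection{The cases $j=0,1,2$}
From \eqref{e.DF}, \eqref{e.EF} and \eqref{e.R} we get
\begin{equation}\label{e.three}
\begin{gathered}
\tfrac1{16}G_0-C\cR\le-D(\zeta^2F_1)\le G_0+C\cR,\\
\tfrac1{16}G_2-C\cR\le-\kappa D(\zeta^2F_A)\le G_2+C\cR,\\
|D(\zeta^2E_1)|\lesssim G_0+\cR .
\end{gathered}
\end{equation}
The first line contains the case $j=0$.

Both $e=(1-\theta)^2$ and $e=\kappa$ satisfy $|\nabla e|\le|\nabla\theta|$. For these $e$, formulas \eqref{e.prod}, \eqref{e.gradp} and \eqref{e.R} give
\begin{equation}\label{e.eF}
D(e\zeta^2F_R)=eD(\zeta^2F_R)+\zeta^2F_RL_\sigma e+O\big(\zeta^2F_R|\ell||\nabla\theta|+\cR\big).
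\end{equation}
For $j=1$ we have $L_\sigma\big((1-\theta)^2\big)\ge|\nabla\theta|^2$. Since $F_1^2/E_1=\langle t\rangle_1\le1+F_1$, we also have
\[
\zeta^2F_1|\ell||\nabla\theta|\le\sqrt{G_0(\cR+G_1)} .
\]
Now \eqref{e.tri} follows from \eqref{e.three}, \eqref{e.eF} and Young's inequality.

For $j=2$ we have $\zeta^2F_AL_\sigma\kappa=\gamma\zeta^2F_A|\beta|^2\lesssim\cR$, and by \eqref{e.w},
\[
\zeta^2F_A|\ell||\nabla\theta|\lesssim\sqrt{(G_0+G_2)(\cR+G_1)} .
\]
Again \eqref{e.tri} follows. The same estimates show that
\begin{equation}\label{e.DPsi}
|D\Psi|\lesssim\cR'\equiv\cR+G_0+G_1+G_2 .
\end{equation}

\subsubsection{The case $j=3$}
By \eqref{e.gradq} and \eqref{e.EF},
\[
|\nabla\Psi-\Psi q|\lesssim\zeta^2w_0|\ell|+|\zeta|w|Z|+|\zeta|\frac w{|t|}|Y|+\zeta^2|t||\nabla\theta| .
\]
We have $w\le2|t|$ and $w/t^2\le1+\kappa/A$. With \eqref{e.R} and \eqref{e.w}, this gives $|\nabla\Psi-\Psi q|^2\lesssim\Psi\cR'$. Since $|\nabla|m|^2|\le4A(|\beta|+|\beta^*|)$,
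\[
A^{-2}\big|(\nabla\Psi-\Psi q)\cdot\nabla|m|^2\big|\lesssim\sqrt{G_3\cR'} .
\]
Next, by the identity \eqref{e.rigid},
\[
A^{-2}\Psi L_\omega|m|^2\ge\tfrac12G_3-4A^{-1}\Psi|\ell||\beta| .
\]
To handle the last term, note that $w\le2w_0+\kappa F_A\one_{\{|t|\le A\}}$. The part coming from $w_0$ satisfies
\[
A^{-1}\zeta^2w_0|\ell||\beta|\le\sqrt{G_3(G_0+G_2)} .
\]
For $|t|\le A$ we have $F_A^2=E_A\langle t\rangle_A\le2AE_A$, so
\[
A^{-1}\kappa\zeta^2F_A|\ell||\beta|\le\Big(G_2\cdot\frac{2\kappa}A\zeta^2|\beta|^2\Big)^{1/2}\lesssim\cR' .
\]
Now apply \eqref{e.prod}, in its form with $L_\omega$, to $e=A^{-2}|m|^2\le16$. With \eqref{e.DPsi} we obtain $D\Gamma_3\ge\frac12G_3-C\sqrt{G_3\cR'}-C\cR'$. This completes the proof of \eqref{e.tri}.

\subsubsection{Conclusion}
By $X=\theta Z+\zeta\nabla\theta$ and \eqref{e.w},
\[
|\eta\beta^*||X|\le A\sqrt{G_3}\,\frac{|t|}{\sqrt w}\big(|Z|+|\zeta\nabla\theta|\big)\lesssim A(G_3+G_1+\cR).
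\]
Choose absolute constants $K_3,K_2,K_1,K_0$, in this order, each large compared with those before it. Put $\Gamma\equiv A\sum_jK_j\Gamma_j$ where $\xi\ne0$, and $\Gamma\equiv0$ elsewhere. Then $|\Gamma|\lesssim A|\xi\eta|$, so $\Gamma$ is continuous, and \eqref{e.tri} gives $2|\eta\beta^*||X|\le D\Gamma+CA\cR$. This proves the Corrector Lemma, and with it Theorem~\ref{t.main}. \qed

\section{Extremal Pairs of Weights}\label{s.example}

To prove Theorem~\ref{t.sharp}, we define a class of finite pairs with small $A_2$ constant and prescribed testing bounds. We show that it is closed under a gluing operation, and deduce from this that it contains pairs of large norm.

\subsection{Construction of the Pairs}

Fix $h,h_*>0$ and $0<a<\min\{h,h_*\}$. Let $H_+$ be the operator with kernel $|x-s|^{-1}$. Let $\mathcal P$ be the class of finite pairs which satisfy
\begin{gather}
\sup_z\Big(uv+a^2\frac{yu}{|\sigma|}+a^2\frac{yv}{|\omega|}\Big)<4a^2,\label{e.Pa}\\
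\int H_+(\one_I\sigma)^2d\omega<\Big(h^2+a^2-a^2\frac{\sigma(I)}{|\sigma|}\Big)\sigma(I)\quad\text{whenever }\sigma(I)>0,\label{e.Pb}
\end{gather}
and the dual of \eqref{e.Pb} with $h_*$. Two distant unit masses form such a pair. Every pair in $\mathcal P$ has
\begin{equation}\label{e.Pc}
\cA\lesssim a,\qquad\cH^2\le h^2+a^2,\qquad(\cH^*)^2\le h_*^2+a^2 .
\end{equation}

In the orthonormal bases given by the atoms, $T$ has the matrix with entries $\sqrt{\omega(\{x\})\sigma(\{s\})}/(x-s)$. A \emph{copy} of a pair is obtained by multiplying the two weights by $c_1$ and $c_2$, dilating the line by $\sqrt{c_1c_2}$, and translating. This preserves the matrix, the supremum in \eqref{e.Pa}, and membership in $\mathcal P$.

Put $\mu=a^2/h^2$, $\mu_*=a^2/h_*^2$, $c=(1-\mu)/2$ and $c_*=(1-\mu_*)/2$. Given $\pi_1,\pi_2\in\mathcal P$ and a small $\delta>0$, we form a new pair $(\sigma,\omega)$ from six pieces.
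\begin{itemize}
\item The \emph{left cluster} consists of a $\sigma$-atom of mass $\mu$ at $0$ and two copies of $\pi_1$. These have $\sigma$-mass $c$ and $\omega$-mass $\delta^4$, and lie within $O(\delta^2)$ of $-\delta$ and of $\delta$.
\item The \emph{right cluster} consists of an $\omega$-atom of mass $\mu_*$ at $1/a$ and two copies of $\pi_2$. These have $\sigma$-mass $\delta^4$ and $\omega$-mass $c_*$, and lie within $O(\delta^2)$ of $1/a-\delta$ and of $1/a+\delta$.
\end{itemize}
In what follows $\delta\to0$, with $a,\pi_1,\pi_2$ fixed. Both total masses tend to $1$. The constant functions in $L^2(\sigma)$ and $L^2(\omega)$ tend to unit vectors $\mathbf e_1$ and $\mathbf e_2$, carried by the left and the right cluster respectively. The block of $T$ from the left cluster to the right tends to the rank one map $a\langle\cdot,\mathbf e_1\rangle\mathbf e_2$. All other blocks between distinct pieces tend to zero.

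We check that the new pair lies in $\mathcal P$ for small $\delta$.

\subsection{The $A_2$ Condition}

Let $u_i,v_i$ be the Poisson integrals of the piece $(\sigma_i,\omega_i)$. Let $u_L$ and $v_R$ be those of $\sigma$ on the left cluster and of $\omega$ on the right cluster. For $i\ne j$, \eqref{e.area} bounds $u_iv_j$ by $|\sigma_i||\omega_j|$ divided by the squared distance between the pieces. So, uniformly in $z$,
\[
uv=\sum_iu_iv_i+u_Lv_R+o(1),\qquad u_Lv_R\le a^2+o(1).
\]
Also $u_iv_i=O(\delta)$ if $z$ is at distance at least $\delta^{3/2}$ from the copy $i$. If this is so for all four copies, the expression in \eqref{e.Pa} is at most $3a^2+o(1)$.

Otherwise $z$ is within $\delta^{3/2}$ of one copy $i$, which by symmetry we take to be on the left. Then $yu$ and $yu_L$ equal $yu_i+o(1)$, while $yv=o(1)$ and $v_R=(a^2+o(1))y$. The expression in \eqref{e.Pa} is therefore
\[
u_iv_i+2a^2yu_i+o(1)\le u_iv_i+a^2\frac{yu_i}{c}+o(1).
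\]
So \eqref{e.Pa} for $\pi_1$ and $\pi_2$ implies \eqref{e.Pa} for the new pair.

\subsection{The Testing Conditions}

Only finitely many sets of atoms need to be tested, and they do not depend on $\delta$. If $I$ contains no $\sigma$-atom of the left cluster, then $\sigma(I)\to0$, and \eqref{e.Pb} for small $\delta$ follows from \eqref{e.Pb} for the two copies of $\pi_2$.

Otherwise, let $m_0\in\{0,\mu\}$ and $m_1,m_2\in[0,c]$ be the $\sigma$-masses in $I$ of the atom at $0$ and of the two left copies. Put $\bar m=m_0+m_1+m_2=\lim\sigma(I)$. By \eqref{e.Pb} for $\pi_1$, the limit of the left side of \eqref{e.Pb} is at most
\[
\sum_{i=1}^2\big(h^2+a^2-a^2m_i/c\big)m_i+a^2\bar m^2,
\]
and strictly less if $m_1+m_2>0$. So it suffices to prove
\[
2\bar m^2\le m_0/\mu+m_0+(m_1^2+m_2^2)/c,
\]
with strict inequality if $m_1=m_2=0$. If $m_0=0$, then $I$ meets only one of the two copies, and we use $c\le\frac12$. If $m_0=\mu$, we add $\bar m^2\le1$ to the Cauchy--Schwarz inequality $\bar m^2\le\mu+(m_1^2+m_2^2)/c$. Both are strict if $m_1=m_2=0$. The dual condition is symmetric.

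\subsection{The Norm}

Let $\Lambda>\sup_{\mathcal P}\|T\|$; the supremum is finite by Theorem~\ref{t.main}. For $\pi\in\mathcal P$, let $\mathbf M$ be the self-adjoint operator $(f,g)\mapsto(T^*g,Tf)$ on $L^2(\sigma)\oplus L^2(\omega)$. Let $\mathbf e$ be the normalized constant function in $L^2(\sigma)$, and put
\[
\rho(\pi)\equiv\big\langle(1-\mathbf M/\Lambda)^{-1}\mathbf e,\mathbf e\big\rangle=\sum_{n\ge0}\Lambda^{-2n}\|\mathbf M^n\mathbf e\|^2\ge1 .
\]
Define $\rho^*(\pi)$ in the same way, from the normalized constant in $L^2(\omega)$. The suprema $\bar\rho,\bar\rho^*$ of these quantities over $\mathcal P$ are finite.

For the glued pair, $\mathbf M$ tends to
\[
\mathbf M'=(\mathbf M_1\oplus\mathbf M_2)+a\langle\cdot,\mathbf e_1\rangle\mathbf e_2+a\langle\cdot,\mathbf e_2\rangle\mathbf e_1,
\]
where $\mathbf M_i$ is the direct sum of zero and two copies of the operator of $\pi_i$. The numbers $\rho_i=\langle(1-\mathbf M_i/\Lambda)^{-1}\mathbf e_i,\mathbf e_i\rangle$ are
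\[
\rho_1=\mu+(1-\mu)\rho(\pi_1),\qquad\rho_2=\mu_*+(1-\mu_*)\rho^*(\pi_2).
\]
Let $\mathbf w=(1-\mathbf M'/\Lambda)^{-1}\mathbf e_1$ and $\rho'=\langle\mathbf w,\mathbf e_1\rangle\in[1,\bar\rho]$. Solving on each cluster gives
\[
\langle\mathbf w,\mathbf e_2\rangle=a\Lambda^{-1}\rho_2\rho',\qquad\rho'=\rho_1\big(1+a\Lambda^{-1}\langle\mathbf w,\mathbf e_2\rangle\big).
\]
Hence $\rho'\ge\rho_1$, and then
\[
\bar\rho\ge\rho_1+a^2\Lambda^{-2}\rho_1^2\rho_2,\qquad\text{and dually}\qquad\bar\rho^*\ge\rho_2+a^2\Lambda^{-2}\rho_1\rho_2^2 .
\]
Now let $\rho(\pi_1)\to\bar\rho$ and $\rho^*(\pi_2)\to\bar\rho^*$. In the limit, $\bar\rho-\rho_1=a^2(\rho_1-1)/(h^2-a^2)$, and similarly for the dual. With $\tau=\rho_1\rho_2/\Lambda^2$, the two inequalities become
\[
\rho_1^{-1}\le1-\tau(h^2-a^2),\qquad\rho_2^{-1}\le1-\tau(h_*^2-a^2).
\]
Since $\Lambda^{-2}=\tau/(\rho_1\rho_2)$, the definition \eqref{e.Phi} shows that
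\[
\sup_{\mathcal P}\|T\|\ge\Phi\Big(\sqrt{h^2-a^2},\sqrt{h_*^2-a^2}\Big).
\]

Let $a\to0$, and recall \eqref{e.Pc} and $\cN\ge\|T\|$. We obtain pairs with $\cA\to0$, $\limsup\cH\le h$, $\limsup\cH^*\le h_*$ and $\liminf\cN\ge\Phi(h,h_*)$. Theorem~\ref{t.main} and the strict monotonicity of $\Phi$ force $\cH\to h$, $\cH^*\to h_*$ and $\cN\to\Phi(h,h_*)$. This proves Theorem~\ref{t.sharp}. \qed

\subsection{The $A_2$ Term Is Needed}\label{s.three}

\begin{proposition}
The supremum of $\cN/\max\{\cH,\cH^*\}$ over finite pairs is at least $3$.
\end{proposition}

\begin{proof}
Let $c>1$, and define $0<\rho<1$ by $\rho^2/(1-\rho^2)=2c$. For $1\le j\le n$, give $\sigma$ the mass $\rho^{-2j}$ at $s_j=R^j$, and give $\omega$ the mass $\rho^{2j}x_j^2$ at $x_j=\frac c{1+c}R^j$. As $R\to\infty$, the $(k,j)$ entry of $T$ tends to $\rho^{k-j}$ for $j<k$, to $-c$ for $j=k$, and to $0$ for $j>k$. Since $\rho/(1-\rho)>4c$, testing the matrix on vectors with equal entries gives $\cN\ge3c$ when $n$ and then $R$ are large.

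As $R\to\infty$, each normalized indicator in $L^2(\omega)$ tends to a basis vector. Bounding the norm of a row gives $\cH^*\le\sqrt{c^2+2c}+o(1)$.

Now fix $I$ and $\varepsilon$. For all but at most two of the $k$ with $x_k\in I$, we have $s_k\in I$, and the factors $\chi(|x_k-s_j|/\varepsilon)$, $j\le k$, are all $0$ or all $1$. For such $k$, the limiting matrix gives for $\sqrt{\omega(\{x_k\})}\,H_\varepsilon(\one_I\sigma)(x_k)$ either zero or
\[
\rho^{-k}\Big(\sum_{j<k,\ s_j\in I}\rho^{2(k-j)}-c\Big),
\]
which has modulus at most $c\sqrt{\sigma(\{s_k\})}$. For each exceptional $k$, the terms with $j<k$ contribute at most $\sqrt{2c\,\sigma(I)}$, and the diagonal term at most $c\sqrt{\sigma(\{s_k\}\cap I)}$. So $\cH\le c+2\sqrt c+o(1)$. Let $c\to\infty$.
\end{proof}

\end{document}
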